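# Isogeny classes of $p$-divisible groups have finitely many special fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kisin, Lam, Shankar and Srinivasan conjectured that the $p$-divisible groups geometrically isogenous to a given one over a $p$-adic ring of integers have only finitely many special fibres. We prove this for every prime $p$. The result holds over $\mathcal O_{\mathbb C_p}$, where there is no Galois action. It also holds uniformly in compact analytic families, and for Breuil–Kisin–Fargues modules of arbitrary weights.

## 1. Introduction

Let $K/\mathbb Q_p$ be finite and let $G$ be a $p$-divisible group over $\mathcal O_K$. The isogeny class of $G_{\overline{\mathbb F}_p}$ usually contains infinitely many isomorphism classes. The following conjecture says that only finitely many of them are reached by isogenies in characteristic zero.

**Conjecture** (Kisin–Lam–Shankar–Srinivasan [KLSS, Conjecture 1.6]). *The $p$-divisible groups over $\mathcal O_{\overline K}$ isogenous to $G$ have finitely many special fibres, up to isomorphism over $\overline{\mathbb F}_p$.*

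### Previous results

The conjecture is proved in [KLSS] in two cases:

* the Galois representation $T_pG[1/p]$ is semisimple;
* the image of inertia has finite index in the image of Galois.

The second case includes abelian varieties with supersingular reduction, which answered a question of Poonen. In both cases the proof shows, after an unramified twist, that all groups isogenous to $G$ are defined over fields with one fixed finite residue field. Analogues in equal characteristic, also based on monodromy, appear in [Bh] and [LM].

To my knowledge the general conjecture has remained open. For instance, the two cases above do not cover a nonsplit extension of a Lubin–Tate group of height 2 by its twist by an unramified character of infinite order.

### New results

Throughout, $p$ is any prime and $C$ is a complete algebraically closed extension of $\mathbb Q_p$ with residue field $k=\overline{\mathbb F}_p$, for example $\mathbb C_p$. Special fibres are counted up to isomorphism over $k$.

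**Theorem A.** *Let $G$ be a $p$-divisible group over $\mathcal O_C$. The $p$-divisible groups over $\mathcal O_C$ isogenous to $G$ have finitely many special fibres. In particular, the conjecture is true.*

Fix a trivialisation of $\mathbb Z_p(1)$, and let $\operatorname{HT}(G)\subset T_pG\otimes C$ be the Hodge–Tate subspace $\operatorname{Lie}G\otimes C$. Theorem A is the case of constant $w$ in the next statement.

**Theorem B.** *Let $w:\mathbb Z_p^m\to\bigwedge^dC^h$ be locally analytic; it may have zeros. Consider all $p$-divisible groups $G$ over $\mathcal O_C$ of height $h$ and dimension $d$ such that, in some basis of $T_pG[1/p]$, the line $\bigwedge^d\operatorname{HT}(G)$ is spanned by a value of $w$. These groups have finitely many special fibres.*

**Theorem C.** *Let $M$ be a finite free Breuil–Kisin–Fargues module over $A_{\inf}(\mathcal O_C)$. As $M'$ runs through the finite free Breuil–Kisin–Fargues modules isogenous to $M$, the $F$-crystals $M'\otimes W(k)$ fall into finitely many isomorphism classes.*

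**Corollary D.**

1. *Fix $h$ and $n$. Only finitely many $p$-divisible groups of height $h$ over $k$ have a lift to $\mathcal O_C$ whose Hodge–Tate subspace is defined over an extension of $\mathbb Q_p$ of degree at most $n$.*
2. *The special fibres of the principally polarised abelian schemes over $\mathcal O_C$ in one isogeny class lie in finitely many central leaves.*

Part (1) contains the finiteness theorem of [KLSS] for $p$-divisible groups with a CM lift. The hypothesis on $k$ cannot be dropped (Remark 7.5). The proofs give no explicit bound.

### Method

The method resembles an idea from Hernandez's construction of eigenvarieties without an ordinary locus [He, §§5, 7, 9], which builds on [Bi]. The canonical filtration extends to *some* neighbourhood of the $\mu$-ordinary locus, and a Hecke operator contracts such neighbourhoods into one another. Anything insensitive to that operator can therefore be moved between neighbourhoods. No explicit radius is needed, and hence no bound on $p$.

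We work at every Newton stratum, with the special fibre in a role analogous to that of the finite slope part. Suppose there are infinitely many special fibres. Then the groups accumulate at a point of some stratum, and the slope filtration of that point extends to a neighbourhood. An operator $U$ expands this neighbourhood and changes special fibres only by Frobenius twists.

We use $U$ to push the sequence out to a fixed shell around the limit point. Noetherianity of Tate algebras shows that the new sequence is still relatively compact. Its limit has a strictly smaller polygon, and we conclude by descent.

The normal form in §5 is a Banach-space version of the charts of Fargues and Scholze [FS, §V.3]. We prove it directly and use no theorem from [He] or [FS].

## 2. Notation and quoted results

Put $L=W(k)[1/p]$, with Frobenius $\sigma$. Let $A=W(\mathcal O_{C^\flat})$, with Frobenius $\varphi$. The kernel of $\theta:A\to\mathcal O_C$ is generated by $\xi=p-[\varpi]$, where $\varpi=p^\flat$. It is also generated by $\mu/\varphi^{-1}(\mu)$, where $\mu=[\epsilon]-1$ as usual. Since $k$ embeds in $\mathcal O_{C^\flat}$, we have $L\subset A[1/p]$.

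Normalise the absolute value of $C^\flat$ by $|\varpi|=p^{-2/3}$. On $B^{\mathrm b}=A[1/p[\varpi]]$ there are multiplicative norms
$$\Big\|\sum_n[x_n]p^n\Big\|_r=\sup_n|x_n|^rp^{-n}\qquad(0<r<\infty).$$
They satisfy $\|\varphi x\|_r=\|x\|_{pr}$. For $x\ne0$, the function $\log\|x\|_r$ is convex in $r$.

Let $\mathcal Y$ be $\operatorname{Spa}(A,A)$ with its non-analytic point removed. For an interval $I\subset[0,\infty]$, let $\mathcal Y_I$ be the corresponding region and put $B_I=\mathcal O(\mathcal Y_I)$. Our parameter $r$ is $3/2$ times the parameter $\kappa$ of [SW, §12.2]. For rational $0<a\le c<\infty$:

* $B_{[a,c]}$ is the completion of $B^{\mathrm b}$ for $\max(\|\cdot\|_a,\|\cdot\|_c)$;
* $B_{[0,c]}$ is the completion of $A[1/[\varpi]]$ for $\|\cdot\|_c$;
* $B_{[a,\infty]}$ is the completion of $A[1/p]$ for $\|\cdot\|_a$.

Restriction maps are injective, and $\varphi:B_{pI}\to B_I$ is an isomorphism. We write
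$$R=B_{[1,1]},\qquad R^-=B_{[0,1]},\qquad R^+=B_{[1,\infty]},\qquad D=B_{[1,p]},\qquad \|\cdot\|=\|\cdot\|_1 .$$
Thus $R^\pm$ are closed subrings of $R$, and $R^+\subset D\subset R$. Frobenius gives continuous maps $\varphi:D\to R$ and $\varphi:R^+\to R^+$. The norm of a matrix is the maximum of the norms of its entries.

The map $A\to W(k)$ extends to a Frobenius-equivariant map $R^+\to L$, written $y\mapsto\bar y$. The formula for the norms gives:

**(2.1)** For $y\in R^+$, the function $\|y\|_r$ is nonincreasing on $[1,\infty)$, with limit $|\bar y|$.

**(2.2)** For $y\in R^-$ and $0<r\le1$, we have $\|y\|_r\le\|y\|^r$.

The Fargues–Fontaine curve is obtained from $\mathcal Y_{[1,p]}$ by identifying its two ends via $\varphi$. A matrix $\Phi\in\mathrm{GL}_h(R)$ therefore defines a vector bundle $\mathcal E(\Phi)$, by gluing the trivial bundle along $\Phi\varphi$. The isomorphisms $\mathcal E(\Phi')\to\mathcal E(\Phi)$ are the matrices $g\in \mathrm{GL}_h(D)$ with $\Phi'=g^{-1}\Phi\varphi(g)$.

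We use the following known results.

**(F1)** ([FF, Théorème 8.2.10]; [SW, Theorem 13.4.1].) Every vector bundle of rank $h$ on the curve is isomorphic to $\mathcal E(b)$ for some $b\in\mathrm{GL}_h(L)$. Vector bundles satisfy the usual Harder–Narasimhan formalism. If $(L^h,b\sigma)$ is isoclinic of slope $\alpha$, then $\mathcal E(b)$ is semistable of slope $-\alpha$.

**(F2)** ([FF, §11.1]; [SW, Theorem 13.2.1].) Restriction of $\varphi$-modules from $\mathcal Y_{[1,\infty]}$ to $\mathcal Y_{[1,\infty)}$ is fully faithful. Hence, if $\Psi,\Psi'\in \mathrm{GL}_h(R^+)$ and $g\in \mathrm{GL}_h(D)$ satisfy $\Psi'=g^{-1}\Psi\varphi(g)$, then $g\in \mathrm{GL}_h(R^+)$.

**(F3)** ([Ke, Theorem 3.9]; [SW, Theorem 14.2.1].) Vector bundles on $\mathcal Y$ are equivalent to finite free $A$-modules. Hence $R^+\cap R^-=A$ and $\mathrm{GL}_h(R)=\mathrm{GL}_h(R^+)\,\mathrm{GL}_h(R^-)$.

A *BKF module* is a finite free $A$-module $M$ with a $\varphi$-semilinear isomorphism $M[1/\xi]\to M[1/\varphi(\xi)]$. An *isogeny* is a Frobenius-equivariant isomorphism $M[1/p]\cong M'[1/p]$. The *special fibre* of $M$ is $M\otimes_AW(k)$, a lattice in an isocrystal.

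**(F4)** ([BMS, Lemma 4.26].) If $M$ has rank $h$, then $T(M)=(M\otimes W(C^\flat))^{\varphi=1}$ is free of rank $h$ over $\mathbb Z_p$, and $M[1/\mu]=T(M)\otimes A[1/\mu]$. We obtain a lattice
$$\Xi(M)=M\otimes B_{\mathrm{dR}}^+\subset T(M)\otimes B_{\mathrm{dR}}.$$

**(F5)** ([SW, Theorems 14.4.1 and 17.5.2].) A $p$-divisible group $G$ over $\mathcal O_C$ has a functorial BKF module $M$, with $T(M)=T_pG$ and $\xi\,\Xi(M)=\theta^{-1}(\operatorname{HT}(G))\subset T_pG\otimes B_{\mathrm{dR}}^+$. The special fibre of $M$ is the Dieudonné module of $G_k$, suitably normalised, and so it determines $G_k$.

We also need a quantitative factorisation near the identity. Let
$$\Gamma=\{\gamma\in M_h(R):\|\gamma-1\|\le 1/p\},\qquad \Gamma^\pm=\Gamma\cap M_h(R^\pm).$$
These are complete groups. Left and right multiplication by elements of $\Gamma$ preserve norms.

**Lemma 2.1.**

1. *Every $x\in R$ with $\|x\|\le1$ is a sum $x^++x^-$ with $x^\pm\in R^\pm$, where $\|x^-\|\le\|x\|$ and $\|x^+\|_r\le\|x\|^r$ for all $r\ge1$.*
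2. *Every $\gamma\in\Gamma$ is a product $\gamma^+\gamma^-$ with $\gamma^\pm\in\Gamma^\pm$, where $\|\gamma^+-1\|_r\le\|\gamma-1\|^r$ for all $r\ge1$.*

*Proof.* (1) For $x=\sum[x_n]p^n\in B^{\mathrm b}$, take $x^+=\sum_{n\le0}[x_n]p^n$. For $n\le0$ we have $|x_n|\le1$ and $|x_n|^rp^{-n}\le(|x_n|p^{-n})^r$, which gives the claim. A general $x$ is a convergent sum of elements of $B^{\mathrm b}$ of norm at most $\|x\|$, and we split each term.

(2) Put $\gamma_0=\gamma$. Write $\gamma_j-1=x_j^++x_j^-$ as in (1), and set
$$\gamma_{j+1}=(1+x_j^+)^{-1}\gamma_j(1+x_j^-)^{-1}.$$
Then $\|\gamma_{j+1}-1\|\le\|\gamma_j-1\|^2$. Take $\gamma^+=(1+x_0^+)(1+x_1^+)\cdots$ and $\gamma^-=\cdots(1+x_1^-)(1+x_0^-)$. ∎

## 3. Tame sets

All Banach spaces are over $\mathbb Q_p$, and "analytic" means locally $\mathbb Q_p$-analytic. Every Banach space is isomorphic to some $c_0(J)$, and every closed subspace has a closed complement [Sn, §10]. Continuous multilinear maps, inversion in a Banach algebra, and composites of analytic maps are analytic. The inverse function theorem holds for analytic maps of Banach spaces [Bo, §§4–5].

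**Definition.** A subset of a Banach space $V$ is *tame* if it is contained in the image of an analytic map $\mathbb Z_p^m\to V$ for some $m$.

Tame sets are relatively compact. Subsets, finite unions and finite products of tame sets are tame.

**Lemma 3.1.** *Let $\mathcal T\subset V$ be tame.*

1. *If $f$ is an analytic map from an open set containing the closure of $\mathcal T$ to a Banach space, then $f(\mathcal T)$ is tame.*
2. *Every bounded subset of the cone $\mathbb Q_p\cdot\mathcal T$ is tame.*

*Proof.* Let $\mathcal T\subset u(\mathbb Z_p^m)$ with $u$ analytic.

(1) The compact set $u^{-1}(\overline{\mathcal T})$ has a compact open neighbourhood on which $f\circ u$ is defined. Extend $f\circ u$ by zero outside it.

(2) After subdividing $\mathbb Z_p^m$, we may assume that $u$ is one power series with coefficients tending to zero. Identify $V$ with $c_0(J)$. The coordinates $u_j$ of $u$ lie in the Tate algebra $\mathbb Q_p\langle s_1,\dots,s_m\rangle$ and tend to zero in the Gauss norm.

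This algebra is Noetherian and its ideals are closed. So the ideal generated by all the $u_j$ is closed, and it is generated by finitely many of them, say $u_{j_1},\dots,u_{j_l}$. By the open mapping theorem there is a constant $c$ such that
$$u_j=\sum_{a=1}^l q_{ja}u_{j_a}\qquad\text{with }\|q_{ja}\|\le c\|u_j\|.$$
Hence $w_a=(q_{ja})_{j\in J}$ is an analytic map $\mathbb Z_p^m\to V$, and $u=\sum_au_{j_a}w_a$.

Suppose $t\in\mathbb Q_p$ and $\|tu(s)\|\le p^e$. Then $|tu_{j_a}(s)|\le p^e$ for each $a$, because $u_{j_a}(s)$ is a coordinate of $u(s)$. So $tu(s)$ lies in the image of the analytic map
$$\mathbb Z_p^m\times\mathbb Z_p^l\to V,\qquad (s,y)\mapsto p^{-e}\sum_ay_aw_a(s).\qquad ∎$$

Part (2) is the reason for working with tame sets. A bounded subset of the cone over a compact set need not be relatively compact.

## 4. The special fibre of a pair of matrices

Let $\mathcal C_h$ be the set of isomorphism classes of pairs consisting of an isocrystal of rank $h$ over $k$ and a $W(k)$-lattice in it. Equivalently, $\mathcal C_h$ is $\mathrm{GL}_h(L)$ modulo $b\sim x^{-1}b\sigma(x)$ for $x\in \mathrm{GL}_h(W(k))$. We write $[b]$ for the class of $b$. Frobenius acts by $\sigma[b]=[\sigma(b)]$.

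Call $b$ *decent of period $f$* if $f\alpha\in\mathbb Z$ for every slope $\alpha$ of $(L^h,b\sigma)$, and
$$\sigma^f(b)=b,\qquad b\,\sigma(b)\cdots\sigma^{f-1}(b)=z,\tag{4.1}$$
where $z$ is multiplication by $p^{f\alpha}$ on the isoclinic component of slope $\alpha$.

**Lemma 4.1.** *Every class in $\mathcal C_h$ has a decent representative. In particular, every $\sigma$-orbit in $\mathcal C_h$ is finite.*

*Proof.* Let $(N,F)$ be the isocrystal. By Dieudonné–Manin, for some $f_0$ it has a basis of vectors $e$ with $F^{f_0}e=p^{f_0\alpha(e)}e$ and $f_0\alpha(e)\in\mathbb Z$. Since $k=\overline{\mathbb F}_p$, the union of the fields $\mathbb Q_{p^f}$ is dense in $L$. So the given lattice has a basis in the $\mathbb Q_{p^f}$-span of the vectors $e$, for some multiple $f$ of $f_0$.

This span is the fixed space of $z^{-1}F^f$, so it is $F$-stable. The matrix of $F$ in the chosen basis of the lattice satisfies (4.1). ∎

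A *datum* is a pair $(\Phi,\gamma)\in \mathrm{GL}_h(R)^2$. It describes the bundle $\mathcal E(\Phi)$, pulled back to $\mathcal Y_{[1,\infty)}$ and glued by $\gamma$ to the trivial bundle on $\mathcal Y_{[0,1]}$. The group $\mathrm{GL}_h(D)\times \mathrm{GL}_h(R^-)$ acts on data by
$$(\Phi,\gamma)\cdot(g,x)=(g^{-1}\Phi\varphi(g),\ g^{-1}\gamma x).$$
Data in the same orbit are called *equivalent*.

**Lemma 4.2.**

1. *Every datum is equivalent to one of the form $(\Psi,1)$ with $\Psi\in \mathrm{GL}_h(R^+)$. The class $\operatorname{sp}(\Phi,\gamma):=[\bar\Psi]\in\mathcal C_h$ is well defined.*
2. *Every datum is equivalent to one of the form $(b,Y)$, with $b$ decent, $Y\in \mathrm{GL}_h(R^+)$ and $\bar Y=1$.*
3. *For $\Phi\in\mathrm{GL}_h(R)$ and $Y\in \mathrm{GL}_h(R^+)$, we have $\operatorname{sp}(\Phi,\Phi\varphi(Y))=\sigma\operatorname{sp}(\Phi,Y)$.*

*Proof.* By (F1) and (F3), any datum is equivalent to some $(b_0,Y_0)$ with $b_0\in \mathrm{GL}_h(L)$ and $Y_0\in \mathrm{GL}_h(R^+)$.

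(1) Acting by $(Y_0,1)$ gives a datum of the required form. Suppose that $(\Psi,1)\cdot(g,x)=(\Psi',1)$. Then $g\in \mathrm{GL}_h(R^+)$ by (F2), and $g=x$. So $g\in \mathrm{GL}_h(A)$ by (F3), and $[\bar\Psi']=[\bar\Psi]$.

(2) By Lemma 4.1, choose $x\in \mathrm{GL}_h(W(k))$ such that $g^{-1}b_0\sigma(g)$ is decent for $g=\bar Y_0x$. Then act on $(b_0,Y_0)$ by $(g,x)$.

(3) Write $(\Phi,Y)\cdot(g,x)=(\Psi,1)$ as in (1). Then $x=Y^{-1}g$ lies in both $\mathrm{GL}_h(R^-)$ and $\mathrm{GL}_h(D)$. By the sheaf property it lies in $\mathrm{GL}_h(B_{[0,p]})$, so $\varphi(x)\in \mathrm{GL}_h(R^-)$. Now
$$(\Phi,\Phi\varphi(Y))\cdot(g,\varphi(x))=(\Psi,\Psi),\qquad(\Psi,\Psi)\cdot(\Psi,1)=(\varphi(\Psi),1).\qquad ∎$$

Let $\rho(\Phi,\gamma)$ denote the $\sigma$-orbit of $\operatorname{sp}(\Phi,\gamma)$. Combining (3) with the action of $(b,1)$ gives our basic move. For $b\in \mathrm{GL}_h(L)$ and $\gamma^\pm\in \mathrm{GL}_h(R^\pm)$,
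$$\rho(\Phi,\gamma^+\gamma^-)=\rho\big(b^{-1}\Phi\,\sigma(b),\ b^{-1}\Phi\,\varphi(\gamma^+)\big).\tag{4.2}$$

## 5. A neighbourhood of $b$

### The slope filtration extends

**Lemma 5.1.** *Let $(N,\tau)$ be an isoclinic isocrystal of slope $\lambda$, and extend $\tau$ semilinearly. The map*
$$1-\tau:N\otimes_LD\to N\otimes_LR$$
*is surjective if $\lambda\le0$. It is injective with closed image if $\lambda>0$.*

*Proof.* We may assume that $N$ has a basis $e_0,\dots,e_{m-1}$ with $\tau e_j=e_{j+1}$ for $j<m-1$ and $\tau e_{m-1}=p^{m\lambda}e_0$, and that $m=1$ if $\lambda=0$. Put $\|\sum X_je_j\|_r=\max_jp^{-j\lambda}\|X_j\|_r$. Then
$$\|\tau X\|_r=p^{-\lambda}\|X\|_{pr}.$$

*Case $\lambda<0$.* Let $x\in N\otimes R$. After scaling, its coordinates have norm at most $1/p$. Split $x=x^++x^-$ by Lemma 2.1, and put
$$X=\sum_{n\ge0}\tau^nx^+-\sum_{n\ge1}\tau^{-n}x^-.$$
For $1\le r\le p$, the terms of the first series have norm $O(p^{-n\lambda-p^n})$. By (2.2), those of the second have norm $O(p^{n\lambda})$. So $X\in N\otimes D$, and $(1-\tau)X=x$.

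*Case $\lambda=0$.* Here $\tau=\varphi$. Given $x=\sum[x_n]p^n\in B^{\mathrm b}$, choose $y_n\in C^\flat$ with $y_n-y_n^p=x_n$ and $\max(|y_n|,|y_n|^p)=|x_n|$. Then $[y_n]-[y_n^p]-[x_n]\in p[x_n]A$. Hence $y=\sum[y_n]p^n$ satisfies
$$\max(\|y\|_1,\|y\|_p)\le\|x\|,\qquad\|y-\varphi(y)-x\|\le\|x\|/p.$$
Density and successive approximation give surjectivity.

*Case $\lambda>0$.* It suffices to prove
$$\|X-\tau X\|_1=\max(\|X\|_1,\ p^{-\lambda}\|X\|_p).\tag{5.1}$$
By density we may take $0\neq X\in N\otimes B^{\mathrm b}$. The function $\ell(r)=\log\|X\|_r-\lambda\log r$ is strictly convex on $(0,\infty)$, and $\log\|\tau X\|_r-\lambda\log r=\ell(pr)$.

If (5.1) fails, then $\|X-\tau X\|_r<\max(\|X\|_r,\|\tau X\|_r)$ at $r=1$, and by continuity for all $r$ near $1$. Hence $\ell(r)=\ell(pr)$ near $1$. But for $r$ slightly larger than $1$, strict convexity gives
$$\ell(r)<\ell(1)=\ell(p)<\ell(pr).$$
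This is a contradiction. ∎

For the rest of this section, fix $b$ decent of period $f$. Let $L^h=\bigoplus N_\alpha$ be the slope decomposition for $b\sigma$. Put $\tau(X)=b\varphi(X)b^{-1}$. The isocrystal $(M_h(L),\tau)$ has isoclinic components
$$\mathfrak g_\lambda=\bigoplus_\alpha\operatorname{Hom}_L(N_\alpha,N_{\alpha+\lambda}),$$
where $\mathfrak g_\lambda$ has slope $\lambda$ and $\mathfrak g_\lambda\mathfrak g_{\lambda'}\subset\mathfrak g_{\lambda+\lambda'}$.

For each $\lambda>0$, Lemma 5.1 lets us choose a closed complement $H_\lambda$ of $(1-\tau)(\mathfrak g_\lambda\otimes D)$ in $\mathfrak g_\lambda\otimes R$. Put
$$H=\bigoplus_{\lambda>0}H_\lambda,\qquad |u|=\max_\lambda\|u_\lambda\|\quad(u\in H).$$

**Proposition 5.2.** *On some open neighbourhood of $b$ in $\mathrm{GL}_h(R)$ there are analytic maps $\Phi\mapsto g(\Phi)\in \mathrm{GL}_h(D)$ and $\Phi\mapsto u(\Phi)\in H$, with $g(b)=1$ and $u(b)=0$, such that*
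$$g(\Phi)^{-1}\,\Phi\,\varphi(g(\Phi))=(1+u(\Phi))\,b.$$

*Proof.* Let $H'$ be a closed complement of $\ker(1-\tau)$ in $M_h(D)$. Near the origin of $H'\oplus H$, consider the analytic map
$$(X,u)\mapsto(1+X)(1+u)\,b\,\varphi(1+X)^{-1}\in M_h(R).$$
Its derivative at the origin is $(X,u)\mapsto((1-\tau)X+u)b$. This is an isomorphism by Lemma 5.1. Apply the inverse function theorem. ∎

### The polygon drops away from the origin

Let $a(\Phi)$ be the area between the concave Harder–Narasimhan polygon of $\mathcal E(\Phi)$ and the chord joining its endpoints. The vertices are lattice points, so $a(\Phi)\in\frac12\mathbb Z_{\ge0}$.

**Proposition 5.3.** *If $0\ne u\in H$, then $a((1+u)b)<a(b)$.*

*Proof.* The matrix $1+u$ preserves the filtration by the subspaces $\bigoplus_{\alpha\ge\alpha_0}N_\alpha$, and acts trivially on its graded pieces. So $\mathcal E=\mathcal E((1+u)b)$ has a filtration
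$$0=\mathcal E_0\subset\mathcal E_1\subset\dots\subset\mathcal E_t=\mathcal E.$$
By (F1), the graded pieces $\mathcal Q_j$ are semistable of strictly increasing slopes, and $\bigoplus\mathcal Q_j=\mathcal E(b)$.

The associated graded of a subbundle of $\mathcal E$ is a subsheaf of $\mathcal E(b)$ of the same rank and degree. So the polygon of $\mathcal E$ lies on or below that of $\mathcal E(b)$, with the same endpoints. Suppose that the polygons are equal.

The first Harder–Narasimhan piece $\mathcal P$ of $\mathcal E$ then has the rank and slope of $\mathcal Q_t$. The kernel of $\mathcal P\to\mathcal Q_t$ is zero or semistable of that slope. It lies in $\mathcal E_{t-1}$, all of whose slopes are smaller, so it is zero. Hence $\mathcal P\cong\mathcal Q_t$ and $\mathcal E=\mathcal E_{t-1}\oplus\mathcal P$. Now $\mathcal E_{t-1}$ has the same polygon as $\bigoplus_{j<t}\mathcal Q_j$, and by induction the whole filtration splits.

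A splitting is a matrix $1+X$, with $X\in\bigoplus_{\lambda>0}\mathfrak g_\lambda\otimes D$, such that
$$(1+u)(1+\tau X)=1+X.$$
Let $\lambda$ be minimal with $(u_\lambda,X_\lambda)\ne(0,0)$. The component of this equation in degree $\lambda$ is $u_\lambda=(1-\tau)X_\lambda$. The choice of $H_\lambda$ gives $u_\lambda=0$, and Lemma 5.1 then gives $X_\lambda=0$. This is a contradiction. ∎

### The expanding operator

With $z$ as in (4.1), define $U(u)=z^{-1}uz$. On $H_\lambda$ this is multiplication by $p^{-f\lambda}$. So $U$ is an automorphism of $H$, and for some integer $e\geq1$,
$$p\,|u|\le|Uu|\le p^e|u|.\tag{5.2}$$

We must also follow the second component of a datum. Put $\Omega=\Gamma/\Gamma^-$, with the ultrametric
$$d(\gamma\Gamma^-,\gamma'\Gamma^-)=\inf_{x\in\Gamma^-}\|\gamma-\gamma'x\|\le 1/p.$$
The orbit $\rho(\Phi,\omega)$ is well defined for $\omega\in\Omega$.

**Proposition 5.4.** *There are constants $c,\delta>0$ and maps $\beta_u:\Omega\to\Omega$, defined for $u\in H$ with $|u|\le\delta$, such that*
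$$\rho\big((1+Uu)b,\ \beta_u\omega\big)=\rho\big((1+u)b,\ \omega\big),\tag{5.3}$$
$$d(\beta_u\omega,\beta_{u'}\omega')\le\max\big(c|u-u'|,\ d(\omega,\omega')/p\big).\tag{5.4}$$

*Proof.* By Lemma 2.1, every class in $\Omega$ has a representative $\gamma^+\in\Gamma^+$. Two such representatives differ by an element of $\Gamma^+\cap\Gamma^-=\Gamma\cap M_h(A)$. This group is $\varphi$-stable by (2.1). So we may define
$$\beta(\gamma^+\Gamma^-)=\varphi(\gamma^+)\Gamma^-.$$

Let $\omega=\gamma^+\Gamma^-$ and $\omega'=\gamma^+\eta\Gamma^-$ with $\eta\in\Gamma$. Factor $\eta=\eta^+\eta^-$ by Lemma 2.1. Then $\beta\omega'=\varphi(\gamma^+)\varphi(\eta^+)\Gamma^-$, and
$$\|\varphi(\eta^+)-1\|=\|\eta^+-1\|_p\le\|\eta-1\|^p.$$
Taking the infimum over $\eta$ gives
$$d(\beta\omega,\beta\omega')\le d(\omega,\omega')^p\le d(\omega,\omega')/p.$$

For $u\in H$, define $u^{(0)}=u$ and $u^{(j+1)}=\sigma^j(b)^{-1}u^{(j)}\sigma^j(b)$. Then $u^{(f)}=Uu$ by (4.1). Choose $c>0$ with $\|u^{(j)}\|\le c|u|$ for all $u$ and $0\le j\le f$, and put $\delta=1/(pc)$. If $|u|\le\delta$, each $1+u^{(j)}$ with $0\le j\le f$ lies in $\Gamma$. Applying (4.2) with the matrix $\sigma^j(b)$ gives, for $0\le j<f$,
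$$\rho\big((1+u^{(j)})\sigma^j(b),\ \omega\big)=\rho\big((1+u^{(j+1)})\sigma^{j+1}(b),\ (1+u^{(j+1)})\beta\omega\big).$$
Set
$$\beta_u=(1+u^{(f)})\beta\circ\dots\circ(1+u^{(1)})\beta.$$
Then (5.3) holds. Elements of $\Gamma$ act on $\Omega$ by isometries, and $d(\gamma\omega,\gamma'\omega)\le\|\gamma-\gamma'\|$. Together with the estimate for $\beta$, this gives (5.4). ∎

## 6. The finiteness theorem

**Theorem 6.1.** *Let $\mathcal T\subset M_h(R)$ be a tame set whose closure lies in $\mathrm{GL}_h(R)$. Then $\{\operatorname{sp}(\Phi,1):\Phi\in\mathcal T\}$ is finite.*

*Proof.* Call a sequence of data $(\Phi_i,\gamma_i)_{i\ge1}$ *bad* if

* it converges in $\mathrm{GL}_h(R)^2$,
* the set $\{\Phi_i\}$ is tame, and
* the orbits $\rho(\Phi_i,\gamma_i)$ are pairwise distinct.

Subsequences of bad sequences are bad. Tame sets are relatively compact and $\sigma$-orbits are finite, so a bad sequence exists if the theorem fails. Choose one for which $a(\lim\Phi_i)\in\frac12\mathbb Z_{\ge0}$ is minimal. Steps 1 and 2 modify it without changing the isomorphism class of $\mathcal E(\lim\Phi_i)$.

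**Step 1: moving $\gamma_i$ into $\Gamma$.** Act on the whole sequence by one pair $(g,x)$. By Lemma 4.2(2), we may assume that the limit is $(b,Y)$, with $b$ decent of period $f$, $Y\in\mathrm{GL}_h(R^+)$ and $\bar Y=1$.

For large $i$, Lemma 2.1 gives $\gamma_i=Y\eta_i^+\eta_i^-$ with $\eta_i^\pm\in\Gamma^\pm$ and $\eta_i^+\to1$. By (4.2), the sequence
$$\big(b^{-1}\Phi_i\,\sigma(b),\ b^{-1}\Phi_i\,\varphi(Y\eta_i^+)\big)$$
is bad. Its limit is $(\sigma(b),\varphi(Y))$.

Repeating this $nf$ times gives a bad sequence with limit $(b,\varphi^{nf}(Y))$. By (2.1), $\varphi^{nf}(Y)\to1$ as $n\to\infty$. Since $\Gamma$ is open, we may therefore assume that $\Phi_i\to b$ and that all $\gamma_i$ lie in $\Gamma$.

**Step 2: normal form.** Discard finitely many terms, and act on the $i$-th term by $(g(\Phi_i),1)$, with $g$ as in Proposition 5.2. We may then assume
$$\Phi_i=(1+u_i)b,\qquad u_i\in H,\qquad |u_i|\le\delta,\qquad u_i\to0,\qquad\gamma_i\in\Gamma.$$
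The set $\{u_i\}$ is tame by Lemma 3.1(1).

Suppose $u_i=0$, and write $\gamma_i=\gamma^+\gamma^-$ with $\gamma^\pm\in\Gamma^\pm$. The $i$-th datum is equivalent to $((\gamma^+)^{-1}b\varphi(\gamma^+),1)$. By (2.1), $\overline{\gamma^+}\in1+pM_h(W(k))$, so $\operatorname{sp}(\Phi_i,\gamma_i)=[b]$. This can happen for at most one $i$. So we may assume $u_i\ne0$ for all $i$.

**Step 3: expansion to a fixed shell.** Let $n_i$ be the largest integer with $|U^{n_i}u_i|\le\delta$, and put $v_i=U^{n_i}u_i$. By (5.2),
$$n_i\to\infty,\qquad p^{-e}\delta<|v_i|\le\delta.$$
For each $\lambda$, the components $v_{i,\lambda}=p^{-n_if\lambda}u_{i,\lambda}$ form a bounded subset of the cone over the tame set $\{u_{i,\lambda}\}$. By Lemma 3.1(2) they form a tame set. Hence $\{v_i\}$ is tame.

After passing to a subsequence, $v_i$ converges to some $v\in H$. The lower bound on $|v_i|$ shows that $v\ne0$.

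**Step 4: convergence of the second components.** Put
$$\omega_i=\beta_{U^{-1}v_i}\circ\beta_{U^{-2}v_i}\circ\dots\circ\beta_{U^{-n_i}v_i}(\gamma_i\Gamma^-).$$
By (5.3),
$$\rho((1+v_i)b,\omega_i)=\rho(\Phi_i,\gamma_i).$$
Since $U^{-1}$ decreases norms, applying (5.4) to the outermost $\min(n_i,n_j)$ factors gives
$$d(\omega_i,\omega_j)\le\max\big(c|v_i-v_j|,\ p^{-\min(n_i,n_j)}\big).$$
So $(\omega_i)$ is a Cauchy sequence. Pass to a subsequence with $d(\omega_i,\omega_{i+1})<p^{-i}$. Then choose representatives $\gamma_i'\in\Gamma$ successively, with $\|\gamma'_i-\gamma'_{i+1}\|<p^{-i}$. They converge in $\Gamma$.

The sequence $((1+v_i)b,\gamma_i')$ is therefore bad, and its first components converge to $(1+v)b$. Since $v\ne0$, Proposition 5.3 gives $a((1+v)b)<a(b)$. This contradicts minimality. ∎

## 7. Proofs of the main results

Write $\Lambda=(B_{\mathrm{dR}}^+)^h$. We first express special fibres in terms of $\operatorname{sp}$.

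An element of $A$ whose image in $A/p=\mathcal O_{C^\flat}$ has absolute value greater than $1/p$ is a unit of $R^-$, by the geometric series. This applies to $\varphi^{-j}(\xi)$ for $j\ge0$, and to $\varphi^{-n}(\mu)$ for large $n$. Up to a unit of $A$,
$$\mu=\xi\,\varphi^{-1}(\xi)\cdots\varphi^{1-n}(\xi)\,\varphi^{-n}(\mu).$$
So $\xi$ and $\mu$ are units of $R^-$, and $\varphi^{-1}(\mu)$ is a unit of $B_{[0,p]}$. Also $\varphi(\xi)=p-[\varpi^p]$ is a unit of $R^+$, because $|\varpi|^p<1/p$.

**Lemma 7.1.** *Let $M$ be a BKF module. Choose a basis of $T(M)$, and suppose that $\Xi(M)=P\Lambda$ with $P\in \mathrm{GL}_h(A[1/\xi])$. Then the special fibre of $M$ has class $\operatorname{sp}(P^{-1}\varphi(P),1)$.*

*Proof.* By (F4), a basis of $M$ is given by the columns of a matrix $Z\in \mathrm{GL}_h(A[1/\mu])$. In this basis, Frobenius has matrix
$$\Psi=Z^{-1}\varphi(Z)\in \mathrm{GL}_h(A[1/\varphi(\xi)])\subset \mathrm{GL}_h(R^+).$$
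The special fibre of $M$ has class $[\bar\Psi]=\operatorname{sp}(\Psi,1)$.

Since $Z\Lambda=P\Lambda$, the matrix $g=P^{-1}Z$ and its inverse have entries in $A[1/\mu]\cap B_{\mathrm{dR}}^+$. This intersection is $A[1/\varphi^{-1}(\mu)]$. Indeed, $\mu A=\xi\varphi^{-1}(\mu)A$, we have $\theta(\varphi^{-1}(\mu))\ne0$, and $A\cap\xi^nB_{\mathrm{dR}}^+=\xi^nA$.

Hence $g\in \mathrm{GL}_h(B_{[0,p]})$, and
$$(P^{-1}\varphi(P),1)\cdot(g,g)=(\Psi,1).\qquad ∎$$

Regard $A[1/p]$ as a Banach algebra with unit ball $A$. The maps $\varphi$, $\theta$ and $A[1/p]\to R$ are continuous.

**Corollary 7.2.** *Fix integers $n$ and $l$. Let $\mathcal P\subset M_h(A)$ be tame in $M_h(A[1/p])$, with $\det P=\pm\xi^l$ for all $P\in\mathcal P$. Consider the BKF modules $M$ such that $\Xi(M)=\xi^nP\Lambda$ for some basis of $T(M)$ and some $P\in\mathcal P$. They have finitely many special fibres.*

*Proof.* The matrices
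$$(\xi^nP)^{-1}\varphi(\xi^nP)=\pm\,\xi^{-n-l}\varphi(\xi)^n\operatorname{adj}(P)\,\varphi(P)$$
form a tame subset of $M_h(R)$. They all have the same invertible determinant $(\varphi(\xi)/\xi)^{nh+l}$, so the closure of this set lies in $\mathrm{GL}_h(R)$. Apply Lemma 7.1 and Theorem 6.1. ∎

Fix a $\mathbb Z_p$-linear section $\iota:\mathcal O_C\to A$ of $\theta$. One exists because $\mathcal O_C$ is the $p$-adic completion of a free $\mathbb Z_p$-module. It extends to a continuous linear map $C\to A[1/p]$.

For each subspace $V\subset C^h$ of dimension $d$, choose a Plücker coordinate of maximal absolute value. Then $V$ is spanned by the columns of $\pi\binom{1_d}{y}$, where $\pi$ is a permutation matrix. The entries of $y$ lie in $\mathcal O_C$, and up to sign they are quotients of Plücker coordinates by the chosen one. Put
$$P_V=\pi\begin{pmatrix}1_d&0\\ \iota(y)&\xi 1_{h-d}\end{pmatrix},\qquad\text{so that}\qquad \xi P_V^{-1}=\begin{pmatrix}\xi 1_d&0\\-\iota(y)&1_{h-d}\end{pmatrix}\pi^{-1}.$$
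Then $P_V\Lambda=\theta^{-1}(V)\subset\Lambda$ and $\det P_V=\pm\xi^{h-d}$.

**Lemma 7.3.** *Let $V$ range over a set of $d$-dimensional subspaces, each having a Plücker vector in one fixed tame subset of $\bigwedge^dC^h$. Then the sets $\{P_V\}$ and $\{\xi P_V^{-1}\}$ are tame.*

*Proof.* Scale each Plücker vector by a power of $p$ so that its maximum norm lies in $(1/p,1]$. The scaled vectors form a tame set, by Lemma 3.1(2). Partition this set according to the chosen coordinate. On the closure of each part, that coordinate does not vanish, so division by it is analytic. Now apply Lemma 3.1(1). ∎

### Proof of Theorems A and B

Let $G$ be as in Theorem B, and choose a $\mathbb Z_p$-basis of $T_pG$. In this basis, $\operatorname{HT}(G)$ has a Plücker vector of the form $(\bigwedge^dQ)\,w(s)$ with $Q\in \mathrm{GL}_h(\mathbb Q_p)$. After scaling, we may assume $Q\in M_h(\mathbb Z_p)$. These vectors lie in the image of an analytic map on $M_h(\mathbb Z_p)\times\mathbb Z_p^m$, so they form a tame set.

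By (F5), the BKF module of $G$ has $\Xi=\xi^{-1}P_{\operatorname{HT}(G)}\Lambda$. Theorem B now follows from Lemma 7.3, Corollary 7.2 and (F5).

An isogeny identifies rational Tate modules and Hodge–Tate subspaces. So Theorem A is the case of constant $w$. The conjecture follows by base change from $\mathcal O_{\overline K}$ to $\mathcal O_{\mathbb C_p}$. ∎

### Proof of Theorem C

We write a general lattice as a chain of lattices of the preceding kind.

**Claim.** *Let $\Xi$ be a $B_{\mathrm{dR}}^+$-lattice with $\xi^m\Lambda\subset\Xi\subset\Lambda$. Let $\mathcal Q\subset M_h(A[1/p])$ be a tame set of matrices that are invertible over $B_{\mathrm{dR}}^+$. Then there are an integer $l$ and a tame set $\mathcal P\subset M_h(A)$ of matrices of determinant $\pm\xi^l$, such that every lattice $Q\Xi$ with $Q\in\mathcal Q$ equals $P\Lambda$ for some $P\in\mathcal P$.*

We use induction on $m$. For $m=0$, take $\mathcal P=\{1\}$.

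For $m>0$, put $V=\theta(\Xi)$, so that $P_V\Lambda=\Xi+\xi\Lambda$. The lattice $\Xi'=P_V^{-1}\Xi$ satisfies $\xi^{m-1}\Lambda\subset\Xi'\subset\Lambda$. For $Q\in\mathcal Q$, put $V_Q=\theta(Q)V$. Lemma 7.3 applies to the subspaces $V_Q$, since they have Plücker vectors that are polynomial in $\theta(Q)$.

We have $QP_V\Lambda=P_{V_Q}\Lambda$. Hence the matrix
$$Q'=P_{V_Q}^{-1}\,Q\,P_V$$
lies in $\mathrm{GL}_h(B_{\mathrm{dR}}^+)$. The matrices $\xi Q'=(\xi P_{V_Q}^{-1})QP_V$ form a tame subset of $M_h(A[1/p])$. They are killed by $\theta$, so $Q'\in M_h(A[1/p])$.

Multiplication by $\xi$ is an isometric embedding of $A[1/p]$ into itself, because $A/p$ is a domain. It therefore has a continuous linear left inverse, and the set $\{Q'\}$ is tame. Finally,
$$Q\Xi=P_{V_Q}\,Q'\Xi'.$$
The induction hypothesis, applied to $\Xi'$ and $\{Q'\}$, proves the Claim.

Now let $M$ be a BKF module. Choose a basis of $T(M)$, and write $\Xi(M)=\xi^n\Xi$ with $\Xi\subset\Lambda$. Let $M'$ be isogenous to $M$. In a basis of $T(M')$ we have $\Xi(M')=\xi^nQ\Xi$ for some $Q\in \mathrm{GL}_h(\mathbb Q_p)$.

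Scalars in $\mathbb Q_p^\times$ preserve $\Xi$, so we may take $Q$ in the tame set $M_h(\mathbb Z_p)\cap \mathrm{GL}_h(\mathbb Q_p)$. The Claim and Corollary 7.2 prove Theorem C. ∎

### Proof of Corollary D

(1) There are finitely many extensions of $\mathbb Q_p$ of degree at most $n$ inside $C$. Let $E$ be their compositum. For each $d$, apply Theorem B with $w$ a $\mathbb Z_p$-linear parametrisation of $\bigwedge^d\mathcal O_E^h$.

(2) By Theorem A, only finitely many $p$-divisible groups occur in the special fibres. The principally polarised abelian varieties over $k$ with a given unpolarised $p$-divisible group form a finite union of central leaves. This follows from [Oo, Theorems 2.2 and 3.3], as explained in [KLSS, §3]. ∎

**Remark 7.4.** If $G$ has complex multiplication, then $\operatorname{HT}(G)$ is defined over the splitting field of an étale $\mathbb Q_p$-algebra of degree $h$. So Corollary D(1), with $n=h!$, recovers the finiteness of $p$-divisible groups of height $h$ admitting a CM lift.

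**Remark 7.5.** The hypothesis $k=\overline{\mathbb F}_p$ entered through Lemma 4.1, and Theorem A fails for every larger algebraically closed residue field. Over such a field, take a supersingular principally polarised abelian surface $x$ that is not defined over $\overline{\mathbb F}_p$. Its Frobenius twists are pairwise non-isomorphic. Since supersingular central leaves are finite, they have infinitely many different $p$-divisible groups.

The ordinary locus is dense, so $x$ has a lift to $\mathcal O_C$ whose Hasse invariant has valuation less than $1/2$. The anticanonical tower over this lift [Sc, §3.2] consists of isogenous abelian schemes, and their special fibres are the twists $x^{(p^{-n})}$.
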